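# Abstract polytopes of diameter $2^{\Omega(d)}n$: Larman's bound must be exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larman proved in 1970 that a $d$-polytope with $n$ facets has diameter $O(2^d n)$. The same bound holds for the abstract polytopes of Adler and Dantzig, for normal simplicial complexes, and for connected layer families. We prove that in all three settings the exponential dependence on $d$ is necessary: for $n$ large in terms of $d$, the maximum diameter is $2^{\Theta(d)}n$. We also show that Hähnle's conjectured bound for layer families fails in every rank $d\ge 6$.

## 1. Introduction

A pure simplicial complex has *rank* $d$ if its facets have $d$ vertices. Two facets are adjacent if they share a *ridge*, a face with $d-1$ vertices. The *diameter* of the complex is the diameter of this adjacency graph.

The complex is *normal* if, for every face, the facets containing it induce a connected graph. Equivalently, every link of dimension at least one is connected. An *abstract polytope* [AD] is a normal complex in which every ridge lies in exactly two facets. A simple $d$-polytope with $n$ facets is dual to an abstract polytope of rank $d$ on $n$ vertices. Let $A(d,n)$ be the largest diameter of an abstract polytope of rank $d$ with at most $n$ vertices.

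Let $X_1,\dots,X_T$ be pairwise disjoint nonempty families of $d$-subsets of an $n$-set. A set is *alive* at $t$ if some member of $X_t$ contains it. The sequence is a *connected layer family* (CLF) of rank $d$ if every set is alive on an interval, possibly empty [EHRR]. Sorting the facets of a normal complex by their distance from a fixed facet gives a CLF. Put
$$\lambda_d=\sup\{T/n:\ \text{some CLF of rank } d \text{ on } n \text{ points has } T \text{ layers}\}.$$
CLFs on disjoint ground sets can be concatenated. So for fixed $d$ the maximum number of layers is $(\lambda_d-o(1))n$.

### Previous results

**Upper bounds.** Larman [La] proved the bound $2^{d-3}n$ for polytopes, and Barnette [Ba] improved it by a constant factor. Eisenbrand, Hähnle, Razborov and Rothvoß [EHRR] proved that a CLF satisfies
$$T\le 2^{d-1}n. \tag{1}$$
Normal complexes have diameter at most $2^{d-2}(n-d)$ [Ho, BM]. The Kalai–Kleitman argument [KK], in the form of [BM, Theorem 2.1], gives
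$$T\le n\binom{\lfloor\log_2 n\rfloor+d-1}{d-1}. \tag{2}$$

**Lower bounds.** In [EHRR] there are CLFs of rank $n/4$ with $\Omega(n^2/\log n)$ layers. For multisets, there are examples with $d(n-1)+1$ layers, and Hähnle conjectured that this is optimal (see [Sa]). Holmes [Ho] constructed normal complexes of diameter $\frac32(n-d)$. Bogart and Kim [BK] obtained almost quadratic diameter in a different abstraction, which does not require normality.

Very recently, as reported in [CW], OpenAI announced polytopes whose diameter grows faster than every power of $n$. I know this work only through that report. The reported statement implies that $\lambda_d$ is not bounded by any polynomial in $d$.

However, no family with superpolynomial diameter can show that Larman's constant is exponential. If $T=n^{\omega(1)}$, then (1) forces $\log n=o(d)$, and then (2) gives $T/n=2^{o(d)}$.

### New results

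**Theorem 1.** For every $d\ge3$,
$$\lambda_d\ge \frac{3d-5}{2}\qquad\text{and}\qquad \lambda_d\ge\Big(\frac{11}{9}\Big)^{\lfloor (d-1)/8\rfloor}.$$
The limit $\lim_{d\to\infty}\lambda_d^{1/d}$ exists and lies in $[1.025,\,2]$.

The first inequality refutes Hähnle's conjecture in every rank $d\ge6$.

**Theorem 2.** For all sufficiently large $d$ and all $n\ge n_0(d)$,
$$1.006^{\,d}\,n\ \le\ A(d,n)\ \le\ 2^{d-1}n.$$
The same bounds hold for the largest diameter of a normal complex.

The upper bound is (1); the lower bound is new. We do not claim that our complexes are spheres or convex polytopes, and we do not determine the base of the exponential.

### The idea

Our construction resembles the obstruction to weak decomposability found by Hähnle, Klee and Pilaud [HKP]. Their vertices form two classes $U$ and $V$. Purity forces a surviving face in one class to be completed in the other. A small witness in the other class then makes this completion impossible.

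We use two similar ingredients constructively, although no theorem of [HKP] is needed. A face that has to live long is completed in another class of vertices. Every other face contains a small witness, usually two points of a line, which confines it to one stretch of layers.

Section 3 uses this mechanism to get $\lambda_d>d$. Section 4 uses it again to amplify any such excess exponentially. Sections 5 and 6 turn an arbitrary CLF into an abstract polytope of about four times the rank.

## 2. A family that keeps every point alive

The next lemma combines the layering of multisets by their sum (see [Sa]) with the disjoint coverings of [EHRR]. The coverings come from colouring sets by a modular sum, as in [GS].

**Lemma 3.** Let $d,q\ge2$ and $m>d^2$. There is a CLF of rank $d$ on $qm$ points with $(d(q-1)+1)(m-d^2)$ layers. It has $((d-2)(q-1)+1)(m-d^2)$ consecutive layers in each of which every point is alive.

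*Proof.* The ground set is $\{0,\dots,q-1\}\times\mathbb Z_m$. The *height* $H(\sigma)$ of a set is the sum of its first coordinates, and its *residue* is the sum of its second coordinates. For $0\le h\le d(q-1)$, let $\mathcal F_h$ consist of the $d$-sets of height $h$. Since $m\ge d$, a set $\sigma$ with $|\sigma|<d$ lies in a member of $\mathcal F_h$ exactly when
$$0\le h-H(\sigma)\le (d-|\sigma|)(q-1). \tag{3}$$

Fix $h$. Declare $d^2$ residues *spare*, and call the other $m-d^2$ residues *colours*. Colour each member of $\mathcal F_h$ by its residue, unless that residue is spare.

Let $R$ be a $(d-1)$-set satisfying (3). Its completions in $\mathcal F_h$ realise all but at most $d-1$ residues. So $R$ misses at most $d-1$ colours, and it has at least $d^2-d+1$ spare completions.

Form a bipartite graph that joins each pair $(R,c)$, where $R$ misses the colour $c$, to the spare completions of $R$. Each pair has degree greater than $d(d-1)$, and each spare set has degree at most $d(d-1)$. By Hall's theorem the pairs can be matched to distinct spare sets. Give the set matched to $(R,c)$ the colour $c$, and discard the unmatched spare sets. Now every such $R$ has a completion of every colour.

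Let layer $(h,c)$ consist of the members of $\mathcal F_h$ of colour $c$, and order the layers lexicographically. A $d$-set lies in at most one layer. A smaller set is alive at $(h,c)$ exactly when (3) holds, which is an interval condition on $h$. Finally, every point satisfies (3) when $q-1\le h\le(d-1)(q-1)$. ∎

## 3. Completing faces on the other side

**Proposition 4.** For $d\ge3$ we have $\lambda_d\ge (3d-5)/2$.

*Proof.* Let $p=4^k$ with $k$ large. Lemma 3, with $q=m=2^k$, gives two CLFs on $p$ points:

- $Y$, of rank $d$ with $S=(d-2-o(1))p$ layers, in which every point is always alive;
- $Y'$, of rank $d-1$ with $S'=(d-1-o(1))p$ layers.

Here $o(1)$ refers to $k\to\infty$.

The ground set is a disjoint union of affine planes $U_1,\dots,U_r$ of order $p$. In each plane reserve two of the $p+1$ directions, called *left* and *right*. The layers come in phases
$$I_1,\ B_1,\ I_2,\ B_2,\ \dots,\ B_{r-1},\ I_r .$$

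*The inner phase $I_i$.* Take the $p-1$ unreserved directions of $U_i$ in turn. For each direction, put a copy of $Y$ on each of its $p$ lines and run these copies simultaneously, so that the $s$-th layer is the union of their $s$-th layers. This phase has $(p-1)S$ layers.

*The bridge $B_i$.* Write $U=U_i$ and $V=U_{i+1}$. Split $U$ into halves $U',U''$, each a union of $p/2$ right lines. Split $V$ into halves $V',V''$, each a union of $p/2$ left lines. Arrange the halves in the directed cycle
$$U'\to V'\to U''\to V''\to U',$$
and let $H^+$ denote the successor of a half $H$. On each half $H$, let $Y^H$ be the concatenation of $p/2$ copies of $Y'$, one on each of the lines that make up $H$. For $1\le s\le pS'/2$, the $s$-th layer of $B_i$ consists of all sets
$$\{v\}\cup G,\qquad H\text{ a half},\quad v\in H,\quad G\in Y^{H^+}_s .$$

Let $\sigma$ be a nonempty set that is alive somewhere. There are three cases.

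1. **$\sigma$ is a single point of $U_i$.** It is alive throughout $B_{i-1}$, $I_i$ and $B_i$ (those that exist), and nowhere else.

2. **$\sigma$ contains two points of one plane.** If the line through them is unreserved, then $\sigma$ lies on that line and is alive exactly when it is alive in that line's copy of $Y$. If the line is reserved, it determines a bridge and a half $H^+$. Then $\sigma$ consists of a subset of $H^+$ and at most one point of $H$. It is alive exactly when $\sigma\cap H^+$ is alive in $Y^{H^+}$.

3. **$\sigma=\{v,w\}$, with $v,w$ in consecutive planes.** Their halves are joined by exactly one arrow, say $v\in H$ and $w\in H^+$. Then $\sigma$ is alive exactly when $w$ is alive in $Y^{H^+}$.

In each case $\sigma$ is alive on an interval. Members of layers fall under case 2, which shows that the layers are disjoint. Therefore
$$\lambda_d\ge\frac{r(p-1)S+(r-1)pS'/2}{rp^2}.$$
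As $r,k\to\infty$, the right side tends to $(d-2)+(d-1)/2$. ∎

## 4. Amplification

The following product adds ranks and, up to a factor $a$, multiplies the ratios $T/n$.

**Proposition 5.** For $a\ge2$ and $b\ge1$,
$$\lambda_{a+b-1}\ \ge\ \frac{\lambda_a}{a}\,\lambda_b .$$

*Proof.* Let $X$ be a CLF of rank $a$ with $T$ layers on a linearly ordered set $V$. Let $Y$ be a CLF of rank $b$ with $S$ layers on a set $W$. Choose a prime $p\ge\max(T,|W|)$, regard $W$ as a subset of $\mathbb F_p$, and put $P=W\times\mathbb F_p$.

For each $t\in\{1,\dots,T\}$, the $p$ lines
$$\{(w,tw+c):w\in W\},\qquad c\in\mathbb F_p,$$
partition $P$. Let $Y^t$ be the concatenation of $p$ copies of $Y$, one on each of these lines. It has $pS$ layers. Two points determine the slope of a line through them, so:

$(*)$ For two distinct points of $P$, there is at most one $t$ such that some member of $Y^t$ contains both.

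Given an $a$-set $F=\{v_0<\dots<v_{a-1}\}$ and a map $\varphi:F\to\mathbb Z_a$, define the *host* of $(F,\varphi)$ to be $v_i$, where $i\equiv\sum_{v\in F}\varphi(v) \pmod a$. Any $u\in F$ can be made the host by changing only $\varphi(u)$.

The new ground set is $V\times\mathbb Z_a\times P$. The layers are indexed by pairs $(t,s)$ with $1\le t\le T$ and $1\le s\le pS$, in lexicographic order. Layer $(t,s)$ consists of all sets
$$\{(v,\varphi(v),y_v):v\in F\setminus\{u\}\}\ \cup\ \{(u,\varphi(u),y):y\in G\}. \tag{4}$$
Here $F\in X_t$, the map $\varphi$ is arbitrary, $u$ is the host of $(F,\varphi)$, the points $y_v\in P$ are arbitrary, and $G\in Y^t_s$. Each such set has $a+b-1$ elements.

Let $\sigma$ be a subset of one of the sets (4), and let $\pi$ be the projection to $V$. Again there are three cases.

1. **Two elements of $\sigma$ lie over the same $u\in V$.** Then $u$ is the host in every set (4) containing $\sigma$, and $t$ is determined by $(*)$. Let $\sigma_u\subseteq P$ be the set of last coordinates of the elements of $\sigma$ over $u$. We can keep $F$, $\varphi$ and the $y_v$ fixed while varying $G$. So $\sigma$ is alive at $(t,s)$ exactly when $\sigma_u$ is alive at $s$ in $Y^t$.

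2. **$\pi$ is injective on $\sigma$ and $|\sigma|=a$.** Then $\sigma$ determines $F$ and $\varphi$, hence also $t$ and the host $u$. As before, $\sigma$ is alive at $(t,s)$ exactly when $\sigma_u$ is alive at $s$ in $Y^t$.

3. **$\pi$ is injective on $\sigma$ and $|\sigma|<a$.** We claim that $\sigma$ is alive at $(t,s)$ exactly when $\pi(\sigma)$ is alive at $t$ in $X$. Necessity is clear. Conversely, suppose $\pi(\sigma)\subseteq F\in X_t$. Choose $u\in F\setminus\pi(\sigma)$, and extend the values of $\varphi$ prescribed by $\sigma$ so that $u$ is the host. Choose the $y_v$ to agree with $\sigma$, and take any $G\in Y^t_s$. The resulting set (4) contains $\sigma$.

In each case $\sigma$ is alive on an interval. A set (4) itself falls under case 1 or 2, so it determines $t$ and $G$, and hence $s$. Thus the layers are disjoint.

We have built a CLF with $TpS$ layers on $ap|V||W|$ points. Taking suprema over $X$ and $Y$ finishes the proof. ∎

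**Proof of Theorem 1.** The first inequality is Proposition 4. The layers $\{\{t,\dots,t+b-1\}\}$ show that $\lambda_b\ge1$ for every $b$. Iterating Proposition 5 therefore gives
$$\lambda_d\ge(\lambda_a/a)^{\lfloor (d-1)/(a-1)\rfloor}\qquad(a\ge2). \tag{5}$$
Since $\lambda_9\ge11$, the case $a=9$ is the second inequality.

By (5), $\liminf_d\lambda_d^{1/d}\ge(\lambda_a/a)^{1/(a-1)}$ for every $a$. Taking the upper limit in $a$ shows that $\lim\lambda_d^{1/d}$ exists. It is at least $(11/9)^{1/8}>1.025$, and it is at most $2$ by (1). ∎

## 5. From layer families to products of graphs

Members of distant layers of a CLF may share a ridge, so a long CLF is not yet a complex of large diameter. We convert it in two steps.

Let $\Gamma$ be a simple graph. Elements of $V(\Gamma)^d$ are called *words*. Two words are adjacent if they differ in exactly one entry and the two values there are adjacent in $\Gamma$. Sets of words carry the induced graph.

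A *box* is a product $B=B_1\times\dots\times B_d$ in which each factor is a single vertex, the two ends of an edge, or all of $V(\Gamma)$. Factors of the last kind are *free*. A subset of $B$ has a *monotone direction* if there is an edge factor $B_i=\{x,y\}$ such that changing the $i$-th entry from $x$ to $y$ never leaves the subset.

Call $Z\subseteq V(\Gamma)^d$ *good* if:

- **(G1)** $Z\cap B$ is connected or empty for every box $B$;
- **(G2)** $Z\cap B$ has a monotone direction whenever $B$ has an edge factor and no free factor.

**Proposition 6.** Let $X_1,\dots,X_T$ be a CLF of rank $d$ on an $n$-set $V$, and let $\ell\ge d+1$. There are a graph $\Gamma$, with $4n(\ell+2T+2)$ edges and no isolated vertices, and a good set $Z\subseteq V(\Gamma)^d$ of diameter at least $T\ell$.

*Proof.* **The graph.** For each $v\in V$ take a cycle on the *base vertices* $(v,x)$, $x\in\mathbb Z_{4\ell}$. Those with $x\in\{0,\ell,2\ell,3\ell\}$ are *ports*. For each $j=0,\dots,T$ add a *hub* $h_j$. For each $j$ and each port $b$, add a *gate* $g_{j,b}$ adjacent to $b$ and $h_j$. The hub $h_j$ and the gates $g_{j,b}$ have *index* $j$. A base vertex $(v,x)$ and any gates attached to it *lie over* $v$. The number of edges is $4\ell n+8n(T+1)$.

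**The words.** Let $A_j=\{0,\dots,\ell-1\}$ for even $j$, and $A_j=\{2\ell,\dots,3\ell-1\}$ for odd $j$.

A *plain word of round $t$* is a word $((v_1,x_1),\dots,(v_d,x_d))$ with $\{v_1,\dots,v_d\}\in X_t$. Its *sum* is $\sum x_i\in\mathbb Z_{4\ell}$.

A *$j$-word* is obtained from a plain word of round $j$ or $j+1$ with sum in $A_j$ by replacing at least one entry. Any entry may be replaced by $h_j$, and a port $b$ may instead be replaced by $g_{j,b}$.

Let $Z$ consist of all plain words and all $j$-words, $0\le j\le T$. We use two observations.

- If some entry is replaced by a hub, the condition on the sum is vacuous, because the hidden value $x_i$ can be adjusted.
- If all values but $x_i$ are fixed, the values of $x_i$ that put the sum in $A_j$ form an arc of $\ell$ vertices. This arc contains a port.

**Proof of (G2).** Changing a gate to its hub or to its port never leaves $Z$. So we may assume that all edge factors of $B$ are cycle edges.

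If the fixed entries include a hub, or include no gate, then $Z\cap B$ is empty or all of $B$. Otherwise $Z\cap B$ is empty or is defined by the condition that the sum lies in some fixed $A_j$, where gates are read as their ports.

In this last case, orient each edge factor from $x$ to $x+1$. The sum is then a constant plus the number $e$ of upper ends chosen. It ranges over at most $d+1\le\ell$ consecutive residues. Both $A_j$ and its complement are arcs with at least $\ell$ elements. So the condition has the form $e\ge e_0$ or $e\le e_0$.

This proves (G2). It also shows that $Z\cap B$ is connected or empty whenever every factor of $B$ is a single vertex or a cycle edge.

**Proof of (G1).** Let $I$ be the set of $i$ for which $B_i$ contains a hub.

Suppose $I=\emptyset$. Change gates to ports wherever $B$ allows it. This connects every word of $Z\cap B$ to one fixed sub-box whose factors are single vertices or cycle edges, and we have just treated such boxes.

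Now suppose $I\ne\emptyset$. The following three claims together prove connectivity.

*(i) For each $j$, the $j$-words in $B$ are connected to one another inside $Z\cap B$.*

Let $w\in B$ be a $j$-word. Then $h_j\in B_i$ for all $i\in I$. Suppose $w$ has no hub entry, and pick $i\in I$. If $w_i$ is a gate, move it to $h_j$. If $w_i$ is a base vertex, then $B_i$ is free. Move $w_i$ along its cycle to a port, keeping the sum in $A_j$, and then through the gate to $h_j$.

Once a hub is present, the sum condition is vacuous, so we can move every other entry indexed by $I$ to $h_j$. The $j$-words of $B$ that equal $h_j$ on $I$ form a product of vertices and edges: each entry $i\notin I$ ranges over $B_i$ with any gate of index other than $j$ removed. This product is connected.

*(ii) A plain word of round $t$ in $B$ is connected inside $Z\cap B$ to a $j$-word, for both $j=t-1$ and $j=t$.*

Pick $i\in I$. The factor $B_i$ contains a base vertex and a hub, so it is free. Move the $i$-th entry along its cycle to a port for which the sum lies in $A_j$, and then to the gate of index $j$.

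*(iii) If $B$ contains a $j$-word $w$ and a $k$-word $w'$ with $j<k$, then it contains a plain word of every round $t$ with $j<t\le k$.*

Let $B_i$ be a factor that is not free. Then $w_i$ and $w_i'$ are equal or adjacent. Vertices of different indices are never adjacent, and hubs are not adjacent to base vertices. So at least one of $w_i,w'_i$ is a base vertex, and both lie over the same $v_i\in V$.

These points $v_i$ are distinct. They lie in a common member of $X_j\cup X_{j+1}$ and in a common member of $X_k\cup X_{k+1}$, where $X_0=X_{T+1}=\emptyset$. Since $X$ is a CLF, they lie in some $F\in X_t$. Use the base vertices just found in the non-free positions, and base vertices over the remaining points of $F$ in the free positions. This gives the required word, and (G1) follows.

**The diameter.** Adjacent plain words have the same round, and their sums differ by $1$. A $j$-word is never adjacent to a $k$-word with $k\ne j$. If a plain word is adjacent to a $j$-word, the latter has exactly one gate and no hub. The plain word then has round $j$ or $j+1$ and sum in $A_j$.

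So a path can change the index only by $1$ at a time. To do so it must pass through plain words whose sum moves between $A_{t-1}$ and $A_t$, which takes at least $\ell$ steps. Both $0$-words and $T$-words exist by (ii), and they are at distance at least $T\ell$. ∎

## 6. From good sets of words to abstract polytopes

**Proposition 7.** Let $d\ge2$, let $\Gamma$ have no isolated vertices, and let $Z\subseteq V(\Gamma)^d$ be nonempty and good. There is an abstract polytope of rank $4d-1$, with at most $5d\,|E(\Gamma)|$ vertices, whose diameter is at least $\frac12\operatorname{diam}Z$.

*Proof.* **Construction.** For a vertex $x$ of degree $\delta$, let $Q_x$ be the stacked $3$-ball on $\{1,\dots,4\delta\}$ with tetrahedra $\{i,i+1,i+2,i+3\}$. All its edges lie on its boundary. The triangles $\{i,i+1,i+3\}$ with $i\equiv1\pmod 4$ are $\delta$ pairwise disjoint boundary triangles. Assign them to the edges of $\Gamma$ at $x$.

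For each edge $xy$ of $\Gamma$, glue $Q_x$ to $Q_y$ along the two triangles assigned to it. The result is a simplicial complex with $8|E(\Gamma)|-3|E(\Gamma)|=5|E(\Gamma)|$ vertices. A nonempty face lies in exactly two of the balls if it lies in a glued triangle, and in exactly one otherwise.

Call the unglued boundary triangles of $Q_x$ *exposed*. Every edge of $Q_x$ lies in two boundary triangles, at most one of which is glued. So every edge of $Q_x$ lies in an exposed triangle of $Q_x$.

Take $d$ disjoint copies of this complex, called *blocks*. In their join, let
$$M=\bigcup_{w\in Z}Q_{w_1}*\dots*Q_{w_d}.$$
The complex $M$ is pure of rank $4d$. Each facet determines its word $w$, and each ridge lies in at most two facets.

Let $\Delta$ be generated by the ridges of $M$ that lie in exactly one facet. Each facet of $\Delta$ inherits a word. Every word of $Z$ occurs, as one sees by using an exposed triangle.

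Write a face of $M$ blockwise as $\sigma=(\sigma_1,\dots,\sigma_d)$. The sets $\{x:\sigma_i\in Q_x\}$ are the factors of a box $B(\sigma)$. The words of the facets of $M$ containing $\sigma$ are exactly those of $Z\cap B(\sigma)$.

**Step 1: $M$ is normal.** The facets that contain $\sigma$ and have a given word are connected, because a join of balls is normal. Two adjacent words of $Z\cap B(\sigma)$ have facets that contain $\sigma$ and are adjacent across the corresponding glued triangle. Now apply (G1).

It follows that a face of $M$ with $4d-2$ vertices has a path or a cycle as its link. So it lies in two facets of $\Delta$ or in none. Thus every ridge of $\Delta$ lies in exactly two facets.

**Step 2: the diameter.** Adjacent facets of $\Delta$ share a face $\sigma$ with $4d-2$ vertices. The box $B(\sigma)$ has no free factor and at most two edge factors. By (G1), the words of the two facets are at distance at most $2$ in $Z$. Hence $\operatorname{diam}\Delta\ge\frac12\operatorname{diam}Z$.

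**Step 3: $\Delta$ is normal.** Let $\sigma\in\Delta$ have $4d-k$ vertices, where $k\ge3$. We must show that $L=\operatorname{lk}_\Delta\sigma$, which has rank $k-1$, is connected.

*Case A: every $\sigma_i$ has at least three vertices.*

Exactly $k$ of the $\sigma_i$ are triangles. The link $\operatorname{lk}_M\sigma$ has at most two vertices in each of these blocks and none elsewhere. Every ridge of $L$ lies in two facets. So each component of $L$ has at least $k$ vertices, with equality only if it is the boundary of a simplex.

Suppose that $L$ is disconnected. Then it consists of the boundaries of two disjoint $k$-sets $S,S'$, and all $2k$ possible vertices occur. Since $k\ge3$, any two vertices of $S$ span an edge, so they lie in different blocks. The same holds for $S'$.

Regard the choices of one link vertex from each of the $k$ blocks as the vertices of a $k$-cube. Then $S$ and $S'$ are antipodal. The facets of $\operatorname{lk}_M\sigma$ form a subset $C$ of the cube, and the facets of $L$ are the cube edges with exactly one end in $C$. So $C$ has the same edge boundary as $\{S,S'\}$. Hence $C$ is $\{S,S'\}$ or its complement, and neither of these has a monotone direction.

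But $C$ does have one. If some triangle $\sigma_i$ is interior to a ball, moving in direction $i$ does not change the word. Otherwise all $k$ triangles are glued, so $C=Z\cap B(\sigma)$ and (G2) applies. This is a contradiction.

*Case B: some $\sigma_i$, say $\sigma_1$, has at most two vertices.*

For each $x$ with $\sigma_1\in Q_x$, let $E_x$ be the link of $\sigma_1$ in the complex generated by the exposed triangles of $Q_x$. Then $E_x$ has at least one vertex.

If $|\sigma_1|\le1$, then $E_x$ is connected and contains all vertices of $\operatorname{lk}_{Q_x}\sigma_1$. Indeed, for $\sigma_1=\emptyset$ it contains the whole graph of $Q_x$. For a vertex, it is a cycle through all the neighbours, with at most one edge removed.

For $w\in Z\cap B(\sigma)$, put
$$R_w=\operatorname{lk}_{Q_{w_2}}\sigma_2*\dots*\operatorname{lk}_{Q_{w_d}}\sigma_d,\qquad L_w=E_{w_1}*R_w\subseteq L .$$
If $R_w$ has no vertex, then $|\sigma_1|=4-k\le1$. So $L_w$ is connected whether or not $R_w$ has a vertex.

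For adjacent words $w,w'$ of $Z\cap B(\sigma)$, the complexes $L_w$ and $L_{w'}$ share a vertex:

- If $w_1=w_1'$, take a vertex of $E_{w_1}$.
- Otherwise $R_w=R_{w'}$, and we take a vertex of it if there is one.
- If there is none, then $|\sigma_1|\le1$. Take a vertex outside $\sigma_1$ of the triangle $Q_{w_1}\cap Q_{w_1'}$.

By (G1), the union $\bigcup_w L_w$ is connected.

Finally, let $\rho$ be a facet of $L$, and let $w$ be the word of $\sigma\cup\rho$. If $|\sigma_1|\le1$, or if $\rho$ has a vertex outside the first block, then $\rho$ meets $L_w$.

Otherwise $|\sigma_1|=2$ and $\rho$ lies in the first block. Since $|\rho|\ge2$, the set $\sigma_1\cup\rho$ is a tetrahedron of $Q_{w_1}$. Replacing it by another tetrahedron of $Q_{w_1}$ does not change the number of facets of $M$ that contain the ridge. So the whole connected graph $\operatorname{lk}_{Q_{w_1}}\sigma_1$ lies in $L$, and it joins $\rho$ to $E_{w_1}$. Thus $L$ is connected. ∎

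**Proof of Theorem 2.** Start with any CLF of rank $e\ge2$ with $T$ layers on $n$ points. For every $\ell\ge e+1$, Propositions 6 and 7 give an abstract polytope of rank $4e-1$. It has at most $20en(\ell+2T+2)$ vertices and diameter at least $T\ell/2$.

Suspension takes abstract polytopes to abstract polytopes. It raises the rank by one, adds two vertices, and does not decrease the diameter.

For $d\ge7$, put $e=\lfloor(d+1)/4\rfloor$ and suspend at most three times to reach rank $d$. Letting $\ell\to\infty$, and then taking the supremum over CLFs, we obtain
$$\liminf_{N\to\infty}\frac{A(d,N)}{N}\ \ge\ \frac{\lambda_e}{40e}\ \ge\ \frac1{40e}\Big(\frac{11}9\Big)^{\lfloor (e-1)/8\rfloor}.$$
Since $(11/9)^{1/32}>1.006$, the right side exceeds $1.006^d$ for all large $d$. Abstract polytopes are normal, and the upper bound for normal complexes follows from (1). ∎
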